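\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=2.7cm,right=2.7cm,top=2.6cm,bottom=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}\newcommand{\cM}{\mathcal M}\newcommand{\cG}{\mathcal G}
\newcommand{\wf}{\mathbf f}\newcommand{\wg}{\mathbf g}\newcommand{\wt}{\mathbf t}
\newcommand{\ws}{\mathbf s}\newcommand{\wu}{\mathbf u}\newcommand{\wq}{\mathbf p}
\newcommand{\wrr}{\mathbf r}\newcommand{\wc}{\mathbf c}\newcommand{\wo}{\mathbf 0}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\St}{\mathrm{St}}\newcommand{\id}{\mathrm{id}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[One elliptic closed characteristic and $n$-or-infinity]{One elliptic closed characteristic and the $n$-or-infinity conjecture on star-shaped hypersurfaces}
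\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study compact star-shaped hypersurfaces in $\R^{2n}$ without convexity or index assumptions. Firstly, if one closed characteristic is irrationally elliptic and free of sum resonances, then there are at least $n$ simple closed characteristics. Secondly, if it is free of all resonances and the hypersurface is non-degenerate, then there are either infinitely many or exactly $n$, and in the latter case all of them are irrationally elliptic. Thirdly, a non-degenerate hypersurface with finitely many simple closed characteristics is dynamically convex if and only if it carries an orbit of the first kind. Lastly, we prove the strong closing property and a rigidity estimate for hypersurfaces with finitely many simple closed characteristics that carry such an orbit, in particular for all the convex ones.
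\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Sigma\subset\R^{2n}$, $n\ge2$, be a smooth compact star-shaped hypersurface. The Liouville form restricts to a contact form $\lambda$ on $\Sigma$, and the closed orbits of its Reeb flow $\phi^t$, taken up to time shift, are the {\it closed characteristics}. We write $x^k$ for the $k$-th iterate of $x$ and call $x$ {\it simple} if it is not a proper iterate. Let $P_x\in\Sp(2n-2)$ be the linearized Poincar\'e map, and let $\mu_-(x)$, $\mu_+(x)$ and $\hat\mu(x)$ be the lower, upper and mean Conley--Zehnder indices. If $1$ is not an eigenvalue of $P_x$, then $x$ is {\it non-degenerate} and we write $\mu(x)$ for $\mu_\pm(x)$. If this holds for all iterates, $x$ is {\it strongly non-degenerate}.

The hypersurface is {\it non-degenerate} if all its closed characteristics are, {\it dynamically convex} if they all have $\mu_-\ge n+1$, and a {\it pseudo-rotation} if only finitely many are simple. Finally, $x$ is {\it irrationally elliptic} if $P_x$ is symplectically conjugate to a direct sum of plane rotations $R(2\pi\theta_1)\diamond\cdots\diamond R(2\pi\theta_{n-1})$ with $\theta_s\in(0,1)\setminus\Q$.

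Four conjectures say that pseudo-rotations resemble irrational ellipsoids. By the {\it multiplicity conjecture} there are always at least $n$ simple closed characteristics, and by the {\it $n$-or-infinity conjecture} a pseudo-rotation has exactly $n$. Wang, Hu and Long \cite{WHL07} conjectured, in the convex case, that all closed characteristics of a pseudo-rotation are irrationally elliptic. \c{C}ineli, Ginzburg and G\"urel \cite{CGG26a} conjectured that non-degenerate pseudo-rotations are dynamically convex.

The case $n=2$ is well understood, see \cite{CHHL}. For $n\ge3$ even a second closed characteristic is not known to exist in general. The lower bound $n$ was proved for non-degenerate convex hypersurfaces in \cite{LZ02}, for dynamically convex ones in \cite{CGG24}, and for non-degenerate ones under milder index conditions in \cite{DLLW24,FZ26}. A non-degenerate dynamically convex pseudo-rotation has exactly $n$ simple closed characteristics if it is centrally symmetric \cite{CGG24} or if $n=3$ \cite{CGG26b}.

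As for stability, a dynamically convex pseudo-rotation has two irrationally elliptic closed characteristics \cite{CGG26b,LLW25}. If it is non-degenerate, has exactly $n$ simple closed characteristics and satisfies a non-resonance condition, then its Poincar\'e maps are those of an ellipsoid \cite{CGG24}. Duan and Qi \cite{DQ26}, whose paper is our starting point, weakened the index condition under which \cite{CGGM26} excludes hyperbolic orbits. They also proved ellipticity for non-degenerate hypersurfaces in $\R^6$ with exactly three simple closed characteristics, none of index $1$.

For $n\ge3$, each of these results restricts the indices of all closed characteristics. We replace this by a condition on the Poincar\'e map of a single one. Call a simple irrationally elliptic closed characteristic {\it non-resonant} if
\begin{equation}\label{res}
k_1\theta_1+\cdots+k_{n-1}\theta_{n-1}\notin\Z
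\end{equation}
for every non-zero $k\in\Z^{n-1}$. Call it {\it definite} if \eqref{res} holds for the non-zero $k$ with all $k_s\ge0$. This absence of sum resonances goes back to Moser's work on formal stability \cite{M58}. Both conditions hold for almost every vector $(\theta_s)$.

\begin{thm}\label{A}
If a compact star-shaped hypersurface in $\R^{2n}$ carries a definite closed characteristic, then it carries at least $n$ simple closed characteristics.
\end{thm}

Nothing is assumed about the other closed characteristics, not even non-degeneracy.

\begin{thm}\label{B}
Assume that a compact star-shaped hypersurface $\Sigma\subset\R^{2n}$ carries a non-resonant closed characteristic. Then either it has infinitely many simple closed characteristics, or it has $n$ non-resonant ones $x_1,\dots,x_n$ whose inverse periods $1/T_1,\dots,1/T_n$ are linearly independent over $\Q$.

If $\Sigma$ is a non-degenerate pseudo-rotation, then there are no other simple closed characteristics, $P_{x_i}$ is conjugate to the direct sum of the rotations $R(2\pi T_i/T_j)$, $j\ne i$, and $\mu(x_i^k)=n-1+2\sum_{j=1}^n\lfloor kT_i/T_j\rfloor$.
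\end{thm}

The next result shows that our hypothesis holds for every dynamically convex pseudo-rotation. It also reduces the conjecture of \cite{CGG26a} to the existence of one orbit, or to the absence of one index.

\begin{thm}\label{C}
Every dynamically convex pseudo-rotation carries a definite closed characteristic. For a non-degenerate pseudo-rotation the following are equivalent:

{\rm(a)} it is dynamically convex;

{\rm(b)} no closed characteristic has index $n-1$;

{\rm(c)} some closed characteristic is definite.
\end{thm}

The method also gives information on the flow away from its closed orbits.

\begin{thm}\label{D}
Let $\Sigma$ be a pseudo-rotation, possibly degenerate, with a definite closed characteristic of period $T_1$ and rotation numbers $\theta_s$.

{\rm(i)} For every non-zero smooth function $G\ge0$ on $\Sigma$ there is $s\in[0,1]$ such that $(1+sG)\lambda$ has a closed Reeb orbit meeting $\operatorname{supp}G$.

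{\rm(ii)} Let $\eta_m=\max_s\{m\theta_s\}$, where $\{\cdot\}$ is the fractional part. There is $C>0$ such that
$$\|\phi^{mT_1}-\id\|_{C^0(\Sigma)}\le C\sqrt{\eta_m}\,\operatorname{Lip}(\phi^{mT_1}|_\Sigma)\qquad\text{for all }m\in\N.$$
If $\liminf m^{-1}\log\eta_m=-\infty$, a subsequence of $\phi^{mT_1}$ converges to the identity in $C^\infty$.
\end{thm}

By Theorem \ref{C} this applies to all convex pseudo-rotations. Statement (i) is the strong closing property of Irie \cite{I22}. It was proved for ellipsoids in \cite{CDPT24} and for Hamiltonian pseudo-rotations of projective spaces in \cite{CS24}. Statement (ii) is a Reeb counterpart of the rigidity theorems of \cite{B15,GG18}.

\begin{rem}
We do not prove that every pseudo-rotation has a definite closed characteristic. So the conjectures are not settled here for hypersurfaces without one.
\end{rem}

The proofs use a finite-dimensional substitute $V(t)$, $t\in\R$, for filtered symplectic homology over $\F_2$. As in \cite{CGG24}, which builds on \cite{S22}, the dimension of $V(t)$ is bounded for a pseudo-rotation, and the Smith inequality shows that its maximum $D$ is attained on long intervals. The main point is to prove $D=1$, for which \cite{CGG24} uses dynamical convexity.

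We use the product on $V$ and negative times instead. A definite orbit $x$ gives a class $\sigma\in V(T)$ for a suitable large $T$. A local computation along $x$ shows that, for a power $Q$ of $2$ and a small $\delta>0$, multiplication by $\sigma^{2Q}$ is non-zero from $V(Q(\delta-T))$ to $V(Q(\delta+T))$. Where the Smith inequality is an equality, this non-vanishing survives halving the times and the exponent. Hence $\sigma^2\colon V(\delta-T)\to V(\delta+T)$ is non-zero. This map passes through the one-dimensional space $V(\delta)$, so $\sigma$ is invertible up to the shift $\delta$, and $D=1$ follows.

\section{Generating function homology}

From now on we make the following assumption.

\medskip
{\bf (F)} {\it There are finitely many simple closed characteristics $x_1,\dots,x_q$, with periods $T_1,\dots,T_q$.}
\medskip

Put $T_*=\min T_i$ and $\cS=\bigcup T_i\Z$. Fix an even $K\in\N$ divisible by the order of every root of unity that is an eigenvalue of some $P_{x_i}$. We allow negative iterates: $x_i^k$ has action $\mathcal A(x_i^k)=kT_i$ for $k\ne0$, and $\mu_\pm(x^{-k})=-\mu_\mp(x^k)$. A strongly non-degenerate simple $x$ is {\it alternating} if $P_x$ has an odd number of eigenvalues in $(-1,0)$. Cohomology is taken over $\F_2$.

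The generating functions below come from \cite{Gi90,T98}. Products, bar length bounds and Smith theory for them were developed on projective spaces in \cite{A20}.

\subsection{Words}
Let $J$ be the standard complex structure. Let $H$ be the positively $2$-homogeneous function equal to $1$ on $\Sigma$. The flow of $J\nabla H$ is the homogeneous extension of the Reeb flow and is again denoted by $\phi^t$. It has a non-zero fixed point if and only if $t\in\cS$.

Call a positively $1$-homogeneous map $\psi$ of $\R^{2n}$ {\it small} if it is smooth and symplectic off the origin and $\operatorname{Lip}(\psi-\id)<1$. Its {\it generating function} is the $2$-homogeneous $C^1$ function $f$, smooth off the origin, with
$$\psi(z)-z=J\nabla f(u),\qquad u=\tfrac12(z+\psi(z)).$$
Fix $\tau\in(0,T_*)$ such that $\phi^t$ is small for $|t|\le\tau$. We will decrease $\tau$ twice, independently of the iterates involved. The generating functions $f_t$ of $\phi^t$ satisfy $f_{-t}=-f_t$ and the Hamilton--Jacobi equation $\partial_tf_t(u)=H(z)$. So $f_t(u)$ is strictly increasing in $t$ for $u\neq0$.

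A {\it word} is a cyclic sequence $\wf$ of even length $N$ of generating functions $f_{(1)},\dots,f_{(N)}$ of small maps $\psi_1,\dots,\psi_N$. For a polygon $w=(w_j)_{j\in\Z/N}$ in $\R^{2n}$, with midpoints $u_j=\frac12(w_{j-1}+w_j)$, put
$$F_\wf(w)=\sum_jf_{(j)}(u_j)-\frac12\sum_j\langle Jw_{j-1},w_j\rangle .$$
This function is invariant under $w_j\mapsto w_j+(-1)^jv$. We regard it as a function on the quotient vector space $E_N$, with unit sphere $S_N=\{\sum|u_j|^2=1\}$. Writing $u_j=\frac12(z_j+\psi_jz_j)$, one computes
\begin{equation}\label{grad}
\partial F_\wf/\partial w_j=J(z_{j+1}-\psi_jz_j).
\end{equation}
So critical points correspond to fixed points of $\psi_N\cdots\psi_1$, and the same holds for the linearizations. If $\wf$ consists of the quadratic generating functions of the successive pieces of a finely subdivided path $\Psi$ in $\Sp(2n)$, then by the Morse index theorem for generating functions (cf. \cite{V87,A20})
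\begin{equation}\label{morse}
\operatorname{ind}F_\wf=n(N-1)-\mu_+(\Psi).
\end{equation}
For the linearized flow in $\R^{2n}$ along a closed characteristic $y$, the end point is conjugate to $I_2\diamond P_y$ and $\mu_+(\Psi)=\mu_+(y)+1$. Define
$$V_j(\wf)=H^{n(N-1)-j}(E_N,\{F_\wf<0\}).$$
If $\wf\le\wg$ entrywise, restriction gives a {\it continuation map} $V(\wf)\to V(\wg)$.

We abbreviate the entry $f_t$ to $t$. A {\it time word} is a word $\wt=(t_1,\dots,t_N)\in(-\tau,\tau)^N$. Its total time $|\wt|=\sum t_j$ may be negative. The $l$-fold repetition of $\wt$ is $\wt^l$.

\begin{lem}\label{basic}
{\rm(i)} Let $\wf_s$, $0\le s\le1$, be a non-decreasing $C^1$-continuous family of words such that $F_{\wf_s}$ has no non-zero critical point for $s>0$. Then $V(\wf_0)\to V(\wf_1)$ is an isomorphism.

{\rm(ii)} Inserting two consecutive entries $0$ into a word does not change $V$.

{\rm(iii)} Up to isomorphism, $V(\wt)$ depends only on $t=|\wt|$, and is written $V(t)$. It is constant on $[t,t']$ if $(t,t']\cap\cS=\emptyset$. For $0\le t<T_*$ it is $\F_2$, in degree $n$.

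{\rm(iv)} $\dim V(-t)=\dim V(t)$ for $t\notin\cS$.
\end{lem}

\begin{proof}
(i) For $s>0$, homogeneity shows that $0$ is a regular value of $F_{\wf_s}|_{S_N}$. So the inclusions among the open sets $\{F_{\wf_s}<0\}$, $s>0$, are homotopy equivalences. Their increasing union is $\{F_{\wf_0}<0\}$.

(ii) We may compute before passing to the quotient $E_N$. Replace the vertex $w_j$ by three vertices $a,b,a'$. The new function is $F_\wf|_{w_j=a}+\langle A+\frac12Jb,a-a'\rangle$, with $A$ continuous and independent of $b$. Taking $a-a'$ and $A+\frac12Jb$ as new coordinates, we get $F_\wf$ plus a non-degenerate quadratic form of index $2n$. Now use the Thom isomorphism.

(iii) By (ii) we may compare words of equal length. Two such words of total time $t$ are joined by a zigzag of small increases and decreases along which the total time stays in $[t,t+\epsilon)$. Each step is an isomorphism by (i), which also gives the second statement. Finally $F_{(0,0)}=0$.

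(iv) Reversing the order of the vertices and the signs of the entries turns $F$ into $-F$. Apply Alexander duality in $S_N$.
\end{proof}

\subsection{The product}
Let $\wf$ be a word with a marked entry $0$, and let $(\wg,0)$ be another word. Denote by $\wf\circ\wg$ the word obtained by substituting the sequence $\wg$ for the marked entry. The chord joining the two ends of the substituted part cuts a polygon $w$ into polygons $\pi w$ and $\pi'w$, and
\begin{equation}\label{cut}
F_{\wf\circ\wg}=F_\wf\circ\pi+F_{(\wg,0)}\circ\pi'.
\end{equation}
Where the sum is negative, one of the summands is. Hence $a\sigma=\pi^*a\smile\pi'^*\sigma$ defines a product
$$V_i(\wf)\otimes V_j(\wg,0)\to V_{i+j-n}(\wf\circ\wg).$$
It is associative and commutes with continuation maps in both factors.

\begin{lem}\label{unit}
Let $\wt$ be a time word with a marked entry $0$.

{\rm(i)} If $0\le|\ws|<T_*$ and $(|\wt|,|\wt|+|\ws|]\cap\cS=\emptyset$, then multiplication by the generator of $V(\ws,0)$ is an isomorphism $V(\wt)\to V(\wt\circ\ws)$.

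{\rm(ii)} There is a sequence $\wc$ of positive times, independent of $\wt$, such that the continuation map $V(\wt\circ\wo)\to V(\wt\circ\wc)$ is zero. Here $\wo$ is the zero sequence of the same length.
\end{lem}

\begin{proof}
Let $\wo$ have odd length $L$. The form $F_{(\wo,0)}$ descends to a non-degenerate form on the quotient $E'$ of $E_{L+1}$ by the constant polygons, and $(\pi,\pi')$ identifies $E_{N+L-1}$ with $E_N\times E'$. So multiplication by the generator of $V(\wo,0)$ is a Thom isomorphism $V(\wt)\to V(\wt\circ\wo)$. For $\ws\ge\wo$, let $e_\ws\in V_n(\ws,0)$ be the image of that generator. Multiplication by $e_\ws$ is the Thom isomorphism followed by continuation. This proves (i) for $\ws\ge\wo$. The general case follows by a zigzag from $\ws$ to the constant sequence with the same total time.

For (ii) take $\wc=(\tau/2,\dots,\tau/2)$ and a small $\epsilon>0$ with $f_{\tau/2}\ge\epsilon|u|^2$. The class $e_\wc$ comes from $V_n(\epsilon|u|^2,\dots,\epsilon|u|^2,0)$. This quadratic word describes a rotation of $\R^{2n}$ by an angle proportional to $L$. For large $L$ it has $\mu_+>n$, so $V_n=0$ by \eqref{morse}. Thus $e_\wc=0$.
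\end{proof}

We put $c=|\wc|$.

\subsection{Local homology}
Let $|\wt|=a\in\cS\setminus\{0\}$, and write $\wt-s$ for the word with entries $t_j-s$. Near $S_N\cap\{F_\wt=0\}$ define a $C^1$ function $\chi$ by $F_{\wt-\chi(w)}(w)=0$. Then $F_{\wt-s}(w)<0$ if and only if $\chi(w)<s$. The critical set of $\chi$ lies in the level $0$. It consists of one circle $\Gamma_y$ for each closed characteristic $y$ of action $a$. Near these circles $\chi$ is smooth, and along them its Hessian is a positive multiple of that of $F_\wt$. Put
$$C_j(y)=\varinjlim_{U\supset\Gamma_y}H^{n(N-1)-j}(U,U\cap\{F_\wt<0\}),$$
the limit being over neighborhoods in $S_N$. For small $\epsilon>0$, Morse theory for $\chi$ (cf. \cite{C93}) gives an exact sequence
\begin{equation}\label{les}
\cdots\to V_j(\wt-\epsilon)\to V_j(\wt)\to\bigoplus_{\mathcal A(y)=a}C_j(y)\xrightarrow{\ \partial\ }V_{j-1}(\wt-\epsilon)\to\cdots.
\end{equation}
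The middle map is restriction, and we call its values the {\it components} of a class.

\begin{lem}\label{local}
{\rm(i)} The Poincar\'e polynomial of $C(y)$ is $(1+\zeta)p(\zeta)$, where $p$ has non-negative coefficients and exponents in $[\mu_-(y),\mu_+(y)]$. If $y$ is non-degenerate, $C(y)$ has a basis $\check y,\hat y$ in degrees $\mu(y),\mu(y)+1$, where $\hat y$ is the Thom class of the negative bundle of $\Gamma_y$.

{\rm(ii)} If $y$ and $y^l$ have the same nullity, then the groups $C(y)$ for $\wt$ and $C(y^l)$ for $\wt^l$ agree up to the shift $\mu_-(y^l)-\mu_-(y)$.
\end{lem}

\begin{proof}
(i) Extend $\chi$ to be $0$-homogeneous. For $w$ near $\Gamma_y$ put $\psi_j=\phi^{t_j-\chi(w)}$, define $z_j$ as in \eqref{grad}, and set
$$Y(w)_j=J\int_0^1\nabla H\big((1-s)\psi_jz_j+sz_{j+1}\big)\,ds .$$
By \eqref{grad}, $d\chi(Y)$ is proportional to $\sum_j(H(z_{j+1})-H(\psi_jz_j))$. This sum vanishes because $\psi_j$ preserves $H$. So $Y$ induces a local flow on $S_N$ that preserves $\chi$ and has $\Gamma_y$ as a closed orbit.

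It follows that the restriction of $\chi$ to a transversal has an isolated critical point. Its critical groups are finite-dimensional, and by \eqref{morse} they lie in the degrees $[\mu_-(y)+1,\mu_+(y)+1]$ of our grading. They form a local system on $\Gamma_y$ whose cohomology is $C(y)$. On a circle, $H^0$ and $H^1$ of a local system have equal dimension, which gives the first statement. For non-degenerate $y$ the circle is Morse--Bott.

(ii) This is the argument of Gromoll and Meyer \cite{GM69}. The group $\Z_l$ acts on $S_{lN}$ by cyclic shifts and preserves $\chi$. The fixed set is a copy of $S_N$, on which $\chi$ is the function associated with $\wt$. The gradient is tangent to the fixed set, and by assumption the normal Hessian is non-degenerate along the critical circle. Apply the Morse lemma with parameters and the Thom isomorphism.
\end{proof}

The graded group $C(y)$ does not depend on the word: inserting two zeros adds a non-degenerate quadratic form, and deforming $\wt$ with fixed total time keeps $\Gamma_y$ uniformly isolated. By (ii), for $k>0$ the group $C_{*+\mu_-(x^k)}(x^k)$ depends only on $x$ and $\gcd(k,K)$.

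Raising the entries in Lemma \ref{unit}(ii) continuously, we write a zero map $V(t)\to V(t+c)$ as a composition of isomorphisms and of continuation maps from \eqref{les}. Adding up kernels, or cokernels, we obtain for $t>c$
\begin{equation}\label{bound}
\dim V_j(t)\le\sum_{t<\mathcal A(y)\le t+c}\dim C_{j+1}(y),\qquad
\dim V_j(t)\le\sum_{t-c<\mathcal A(y)\le t}\dim C_j(y).
\end{equation}
By (F) and Lemmas \ref{basic} and \ref{local}, $\dim V(t)$ is therefore bounded on $\R$, and $V(t)$ has Euler characteristic $(-1)^n$ for $t\ge0$. Put
$$D=\max_t\dim V(t),\qquad\cM=\{t\in\R\mid\dim V(t)=D\}.$$

The next lemma is modelled on the level products of \cite{GH09}.

\begin{lem}\label{locprod}
Let $x$ be strongly non-degenerate, let $k,m,k+m\ne0$, and assume
\begin{equation}\label{add}
\mu(x^{k+m})=\mu(x^k)+\mu(x^m)-(n-1).
\end{equation}
If homogeneous classes $a\in V(\wt)$ and $\sigma\in V(\ws,0)$ have components $\hat x^k$ and $\hat x^m$, then $a\sigma$ has component $\hat x^{k+m}$.
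\end{lem}

\begin{proof}
Take $w\in\Gamma_{x^{k+m}}$. The part of $w$ belonging to $\ws$ closes up, so $\pi w$ and $\pi'w$ are critical points belonging to $x^k$ and $x^m$. By the Morse--Bott lemma, near these points $F_\wt=|\xi|^2-|\eta|^2$ and $F_{(\ws,0)}=|\xi'|^2-|\eta'|^2$, where $\eta$ and $\eta'$ take values in $\R^d$ and $\R^{d'}$. There $a$ is the pull-back under $\eta$ of the generator of $H^d(\R^d,\R^d\setminus0)$, and similarly for $\sigma$. Hence near $w$ the class $a\sigma$ is the pull-back of the generator of $H^{d+d'}(\R^{d+d'},\R^{d+d'}\setminus0)$ under $\Theta=(\eta\circ\pi,\eta'\circ\pi')$.

By \eqref{cut}, the Hessian of $F_{\wt\circ\ws}$ at $w$ is non-negative on $\ker d\Theta_w$. By \eqref{morse} and \eqref{add}, its negative space $W$ has dimension $d+d'$. So $d\Theta_w|_W$ is invertible. Thus $a\sigma$ is non-zero on a small disc in $w+W$ relative to the punctured disc, on which $F_{\wt\circ\ws}<0$. Its component in $C(x^{k+m})$ is therefore non-zero, and it has degree $\mu(x^{k+m})+1$.
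\end{proof}

\subsection{Smith theory}
The shift by $N$ is an involution of the pair $(E_{2N},\{F_{\wt^2}<0\})$, with fixed pair $(E_N,\{F_\wt<0\})$. Let $V^{\rm eq}(\wt^2)$ be its Borel cohomology, a module over $H^*(B\Z_2)=\F_2[h]$. By the localization theorem \cite[Ch.~VII]{Br72}, the restriction map $V^{\rm eq}(\wt^2)\to V(\wt)[h]$ becomes an isomorphism after inverting $h$. By the Gysin sequence, $\dim V(\wt^2)$ is the rank of $V^{\rm eq}(\wt^2)$ plus twice the number of its cyclic torsion summands.

This gives the Smith inequality $\dim V(2t)\ge\dim V(t)$. Hence $2\cM\subset\cM$. By Lemma \ref{basic}, $\cM$ contains an interval in $(0,\infty)$, so it contains arbitrarily long ones. We also obtain:

\medskip
{\bf (S)} {\it If $|\wt|\in\cM$, then $V^{\rm eq}(\wt^2)$ is free over $\F_2[h]$, the restriction map to $V(\wt)[h]$ is injective, and the forgetful map to $V(\wt^2)$ is surjective.}
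\medskip

Fix a homogeneous $\sigma\in V(\ws,0)$. Let $\wt$ have several marked entries $0$, and let $\wt'$ be obtained by substituting $\ws$ for each of them. Multiplying by $\sigma$ at every marked entry gives a map $M_\wt\colon V(\wt)\to V(\wt')$. The word $\wt^2$ inherits twice as many marked entries.

The following lemma is the main new tool. The equivariant product in its proof is an elementary relative of those in \cite{Se15,W18}.

\begin{lem}\label{descent}
Assume $|\wt|,|\wt'|\in\cM$. If $M_{\wt^2}\ne0$, then $M_\wt\ne0$.
\end{lem}

\begin{proof}
Write $M_\wt(a)=\pi^*a\smile\Pi^*\xi$. Here $\xi=\sigma\times\cdots\times\sigma\in H^d(X,A)$, the pair $(X,A)$ is a product of copies of the pair defining $V(\ws,0)$, and $\Pi$ records the polygons that are cut off. Steenrod's external square of $\xi$ is a class in $H^{2d}_{\Z_2}((X,A)\times(X,A))$, see \cite[Ch.~VII]{SE62}. Its underlying ordinary class is $\xi\times\xi$, and its restriction to the diagonal is $\St\,\xi=\sum_ih^{d-i}Sq^i\xi$.

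The cutting maps for $\wt'^{\,2}$ are equivariant. So multiplication by the pull-back of the external square is a map $\widetilde M\colon V^{\rm eq}(\wt^2)\to V^{\rm eq}(\wt'^{\,2})$ lying over $M_{\wt^2}$. On the fixed pairs it becomes the $\F_2[h]$-linear map
$$\overline M\colon V(\wt)[h]\to V(\wt')[h],\qquad b\mapsto\pi^*b\smile\Pi^*\St\,\xi .$$

Suppose $M_\wt=0$. By the Cartan formula, $\overline M(\St\,a)=\St(M_\wt a)=0$ for every homogeneous $a$. Since $Sq^0=\id$ and the other squares raise the degree, the classes $\St\,a$ span $V(\wt)[h^{\pm1}]$. So $\overline M=0$. Now (S) for $\wt'$ gives $\widetilde M=0$, and (S) for $\wt$ gives $M_{\wt^2}=0$.
\end{proof}

Property (S) also turns local classes into global ones.

\begin{lem}\label{lift}
Let $x$ be simple and strongly non-degenerate, let $k_0\in\Z$ be odd, and let $\wrr$ be a time word whose total time $k_0\mathcal A(x)/2$ lies in the interior of $\cM$. For $v\ge0$ put $k=2^vk_0$, and consider \eqref{les} for the word $\wrr^{2^{v+1}}$. Then $\partial\hat x^k=0$ or $\partial\check x^k=0$. If $v=0$ or $x$ is not alternating, then $\partial\hat x^k=0$.
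\end{lem}

\begin{proof}
Write the word as $\wu^2$ and put $\Gamma=\Gamma_{x^k}$. The sequence \eqref{les} has an equivariant version, compatible with the forgetful map and with restriction to the fixed sets. The summand $C^{\rm eq}(x^k)$ is $H^*_{\Z_2}(\Gamma)\cdot U$, where the equivariant Thom class $U$ lies over $\hat x^k$. Property (S) applies to the target $V^{\rm eq}((\wu-\epsilon)^2)$ of $\partial$.

If $v=0$, the involution rotates $\Gamma$ by half a turn. So $U$ is $h$-torsion, and $\partial U=0$ by (S).

Let $v\ge1$ and argue by induction. Now $\Gamma$ is fixed pointwise and $C^{\rm eq}(x^k)$ is free. Let $\mathcal N$ be the anti-invariant part of the negative bundle, and let $d$ be its rank. Then $U$ restricts to $(h^d+w_1(\mathcal N)h^{d-1})\hat x^{k/2}$, and this factor is a unit once $h$ is inverted. Let $b\in\{\hat x^{k/2},\check x^{k/2}\}$ satisfy $\partial b=0$. There is a homogeneous $b'\in C^{\rm eq}(x^k)$, not divisible by $h$, that restricts to $h^jb$ for some $j$. By (S), $\partial b'=0$. The ordinary class underlying $b'$ is $\hat x^k$ or $\check x^k$. If $b=\hat x^{k/2}$ and $w_1(\mathcal N)=0$, we can take $b'=U$.

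It remains to show that $\mathcal N$ is trivial when $x$ is not alternating. It is the negative bundle of the Hessians of $F_{\wu^2}$ on anti-periodic polygons. These forms are determined by the periodic linear system along $x$ and by the starting time, which parametrizes $\Gamma$. They remain non-degenerate under deformations of that system for which the monodromy has no root of unity other than $1$ as an eigenvalue.

The hyperbolic part of $P_x$ preserves the orientation of its stable space, so it can be deformed through hyperbolic matrices to one with positive eigenvalues. The remaining part has no eigenvalue $-1$. Thus we reach a monodromy $I_2\diamond e^{JS}$ with $S$ symmetric. Every path from the identity to this matrix is homotopic, with fixed ends, to a one-parameter subgroup, since the block $I_2$ absorbs any element of $\pi_1(\Sp(2n))$. For an autonomous system the Hessians do not depend on the starting time, so the bundle is trivial. The deformation is independent of $k$, and we take $\tau$ small enough for the generating functions to exist along it.
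\end{proof}

\section{Index iteration and rotation numbers}

Let $B(\alpha)=1-2\{\alpha\}$ for $\alpha\notin\Z$ and $B(\alpha)=0$ for $\alpha\in\Z$. This function is odd and $1$-periodic. We use Long's iteration formula in the following form.

\begin{thm}[cf. Theorems 1.8.10 and 8.3.1 of \cite{L02}]\label{long}
Let $x$ be simple, and let $R(2\pi\theta_1),\dots,R(2\pi\theta_p)$, $p\le n-1$, be the rotation blocks in the basic normal form of $P_x$. Then $\hat\mu(x)-2\sum\theta_s\in\Z$, and for $k\in\N$
\begin{equation}\label{iter}
\mu_-(x^k)=k\hat\mu(x)+\sum_{s=1}^pB(k\theta_s)-\gamma(k),
\end{equation}
where $\gamma(k)\ge0$ depends only on $\gcd(k,K)$. The parity of $\mu_-(x^k)$ depends only on that of $k$. If $x$ is strongly non-degenerate, then $\gamma=0$, and the parity is constant exactly when $x$ is not alternating. If $p=n-1$, then $P_x$ is conjugate to the sum of these rotations and $\mu_-(x^k)\equiv n-1\pmod 2$.
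\end{thm}

We call the $\theta_s$ the {\it rotation numbers} of $x$. For strongly non-degenerate $x$, formula \eqref{iter} also holds for $k<0$, as both sides are odd. Recall also that $|\mu_\pm-\hat\mu|\le n-1$.

\begin{lem}\label{cone}
A simple irrationally elliptic closed characteristic is definite if and only if $\inf_{m\in\N}\max_s\{m\theta_s\}=0$.
\end{lem}

\begin{proof}
If \eqref{res} fails for a non-zero $k\ge0$, then $\sum k_s\{m\theta_s\}$ is a positive integer for every $m$, so the infimum is positive. Conversely, let $\Lambda=\{k\in\Z^{n-1}\mid k\cdot\theta\in\Z\}$ contain no non-zero non-negative vector. Then neither does its real span. By Stiemke's alternative, $\Lambda^\perp$ contains a vector with positive coordinates. By Kronecker's theorem, $\Lambda^\perp$ is the Lie algebra of the closure of $\N\theta$ in the torus.
\end{proof}

Next comes a version of the common index jump theorem of \cite{LZ02} that is adapted to $\cM$.

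\begin{lem}\label{jump}
Given $\epsilon,L>0$, there are $v\in\N$ and arbitrarily large $T$, together with $m_i\in K\N$ and $N_i\in\Z$, such that for all $i$:

{\rm(i)} $|m_iT_i-T|<\epsilon$ and $|m_i\hat\mu(x_i)-2N_i|<\epsilon$;

{\rm(ii)} $\mu_-(x_i^{m_i+k})=2N_i+\mu_-(x_i^k)$ for $0<kT_i\le2L$;

{\rm(iii)} $2^v\nmid m_i+k$ for $|k|T_i\le2L$, and $2^{-v}[T-L,T+L]$ lies in the interior of $\cM$.
\end{lem}

\begin{proof}
Suppose that all the numbers $T/(KT_i)$ and $T\theta_s(x_i)/T_i$ are close enough to integers, and let $m_i$ be the multiple of $K$ nearest to $T/T_i$. Then (i) and (ii) follow from Theorem \ref{long}. Pick one large such time $T^0$, and then $v$ so that the first half of (iii) holds for it.

These properties persist for $T=T^0+T'$ when all $T'/(2^vKT_i)$ and $T'\theta_s(x_i)/T_i$ are close enough to integers. Such $T'$ occur with bounded gaps. Since $2^v\cM$ contains arbitrarily long intervals, we can also arrange the second half of (iii).
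\end{proof}

\begin{rem}\label{slope}
Let $\epsilon$ be small and $T$ large. If an iterate of $x_l$ has action $T+O(1)$ and mean index $2N_i+O(1)$, then $\hat\mu(x_l)/T_l=\hat\mu(x_i)/T_i$, and hence $N_l=N_i$.
\end{rem}

Let $\cG$ be the abelian group generated by symbols $[\alpha]$, $\alpha\in\R/\Z$, subject to $[-\alpha]=-[\alpha]$ and to $[\alpha]=0$ for rational $\alpha$. It is free, with one basis element for each irrational pair $\pm\alpha$, and it splits as a direct sum over the lines of the $\Q$-vector space $\R/\Q$. Every oriented line defines a homomorphism $\cG\to\Z$, its {\it signed count}. This takes the values $1$ and $-1$ on the two half-lines and $0$ elsewhere. A similar matching of frequencies is used in \cite{CGG26b}.

\begin{lem}\label{fourier}
If the $\alpha_i$ are irrational, $c_i\in\Z$, and $c_0+\sum_{i\ge1}c_iB(k\alpha_i)=0$ for all $k\in\N$, then $c_0=0$ and $\sum c_i[\alpha_i]=0$ in $\cG$.
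\end{lem}

\begin{proof}
Averaging over $k$ gives $c_0=0$. Collect terms so that all $c_i\ne0$ and $\alpha_i\ne\pm\alpha_j$ in $\R/\Z$ for $i\neq j$, and suppose that some term remains. By irrationality, the relation ``$\alpha_i=l\alpha_j$ with $|l|\ge2$'' has no cycles. So some $\alpha_i$ is not a multiple of any other. By equidistribution, the mean over $k$ of $B(k\alpha_j)e^{-2\pi\sqrt{-1}k\alpha_i}$ is $0$ for $j\ne i$ and $1/(\pi\sqrt{-1})$ for $j=i$. Hence $c_i=0$, a contradiction.
\end{proof}

\section{Proofs of main theorems}

\subsection{An invertible class}

\begin{thm}\label{key}
Assume {\rm(F)} and let $x=x_1$ be definite. Then $D=1$.

Moreover, put $\kappa=\min_s\min(\theta_s,1-\theta_s)$. Let $Q\ge2$ be a power of $2$ with $\delta:=T_1/Q<T_*$, let $m\in\N$ satisfy $\{m\theta_s\}<\kappa/Q$ for all $s$, and put $T=mT_1$. Then there are time words $(\ws,0)$ and $(0,\wq,0)$ of total times $T$ and $\delta-T$, and classes $\sigma\in V(\ws,0)$ and $\sigma'\in V(0,\wq,0)$, such that $\sigma'\sigma$ generates $V(\ws,\wq,0)\cong\F_2$. The entries of $\ws$ can be taken in $[0,\tau/2]$, with the first one prescribed.
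\end{thm}

\begin{proof}
Note that $m\ge2$. Write $m=2^vk_0$ with $k_0$ odd.

\medskip
{\bf Claim 1.} {\it The classes exist if $T/2^{v+1}$, $\delta+T$ and $\delta-T$ are interior points of $\cM$.}
\medskip

Choose a word $\wrr$ of total time $T/2^{v+1}$ with entries in $[0,\tau/2]$, with the prescribed first entry and with last entry $0$. Put $(\ws,0)=\wrr^{2^{v+1}}$. By Lemma \ref{lift} and \eqref{les}, there is a homogeneous $\sigma\in V(\ws,0)$ with component $\hat x^m$.

Choose $\wt=(0,\wq,0)$ of total time $\delta-T$, and mark its first and last entries. The word $\wt^Q$ has $2Q$ marked entries and total time $(1-Qm)T_1$. Since $1-Qm$ is odd, Lemma \ref{lift} applies to the word $\wt^{Q/2}$. It gives a homogeneous $a\in V(\wt^Q)$ with component $\hat x^{1-Qm}$.

For $|i|\le Q$ we have $\{(1+im)\theta_s\}=\theta_s+i\{m\theta_s\}$. By \eqref{iter}, the equality \eqref{add} therefore holds for $k=1+im$ with $-Q\le i<Q$. Applying Lemma \ref{locprod} at the $2Q$ marked entries in turn, we find that $M_{\wt^Q}(a)$ has component $\hat x^{1+Qm}$. So $M_{\wt^Q}\ne0$.

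All the times $2^j(\delta\pm T)$, $j\ge0$, lie in $\cM$. Repeated use of Lemma \ref{descent} gives $M_\wt\ne0$. This map is the composition
$$V(0,\wq,0)\xrightarrow{\ \sigma\ }V(\ws,\wq,0)\xrightarrow{\ \sigma\ }V(\ws,\wq,\ws).$$
So the first arrow is non-zero, and its target is $V(\delta)=\F_2$. This proves Claim 1.

\medskip
{\bf Claim 2.} {\it $D=1$.}
\medskip

Take $Q$ so large that $(q+1)\delta<T_*$. By Lemma \ref{cone}, some $m_0$ satisfies $\{m_0\theta_s\}<\kappa/Q$ for all $s$. Let $2^v$ be the largest power of $2$ dividing $m_0$. The integers $m\equiv m_0\pmod{2^{v+1}}$ with $0<\{m\theta_s\}<\kappa/Q$ for all $s$ are the visiting times of a translation of a compact group to an open set, so they have bounded gaps. Hence we can choose one with $[T-2T_*,T+2T_*]\subset2^{v+1}\cM\subset\cM$. By Lemma \ref{basic}(iii) and (iv), Claim 1 applies.

The interval $(T,T+(q+1)\delta]$ contains at most $q$ points of $\cS$. So $(t,t+\delta]\cap\cS=\emptyset$ for some $t=T+i\delta$ with $0\le i\le q$. By Lemma \ref{unit}(i), multiplication by $\sigma'\sigma$ is an isomorphism $V(t)\to V(t+\delta)$. By associativity it factors as
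$$V(t)\xrightarrow{\ \sigma'\ }V((i+1)\delta)\xrightarrow{\ \sigma\ }V(t+\delta).$$
The middle space is $\F_2$ and $t\in\cM$. This proves Claim 2.

\medskip
The Euler characteristic and Lemma \ref{basic} now give $\cM=\R$. So Claim 1 applies to all $Q$ and $m$ as in the statement.
\end{proof}

\subsection{Consequences of $D=1$}
In this subsection we assume $D=1$. The analysis is parallel to that in \cite{CGG24,CGG26a}.

For $t\ge0$ the space $V(t)$ is one-dimensional, of some degree $d(t)\equiv n\pmod2$. Call $y$ {\it visible} if $C(y)\ne0$. By \eqref{les} and Lemma \ref{local}, each action $a>0$ carries at most one visible $y$, and then $C(y)$ has one generator in each of two degrees $j$ and $j+1$. Put $\deg y=j$. The values of $d$ just before $a$ and at $a$ are either $j-1,j+1$ or $j,j$. In the first case, which occurs exactly when $j\equiv n-1\pmod2$, we call $y$ {\it rising}. In both cases
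\begin{equation}\label{deg}
\deg y=\bar d(\mathcal A(y)),\qquad\text{where }\bar d(t)=\tfrac12\big(d(t-0)+d(t)\big).
\end{equation}

By Lemma \ref{local} and Theorem \ref{long}, whether $x_i^k$ is visible or rising, and the value of $\deg x_i^k-\mu_-(x_i^k)$, depend only on $i$ and $\gcd(k,K)$. Call $x_i$ {\it principal} if $x_i^K$ is rising, and let $r$ be the number of principal orbits. Their periods are pairwise incommensurable, because visible orbits have distinct actions.

By M\"obius inversion, the number of rising iterates of $x_i$ with action at most $t$ is $\sum_{e\mid K}c_{ie}\lfloor t/(eT_i)\rfloor$ for some $c_{ie}\in\Z$. Here $\sum_ec_{ie}$ is $1$ if $x_i$ is principal and $0$ otherwise. Hence, for a constant $\rho$ and all $t>0$,
\begin{equation}\label{stair}
\bar d(t)=\rho t+n-r+\sum_{i}\sum_{e\mid K}c_{ie}B\big(t/(eT_i)\big).
\end{equation}
Fix a multiple $K'$ of $K$ that clears the denominators of all the rational numbers among the $T_i/(eT_j)$.

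\begin{lem}\label{count}
Let $x_i$ be principal. On every oriented line of $\R/\Q$, the rotation numbers of $x_i$ have the same signed count as the numbers $T_i/T_j$, where $x_j$ runs over the other principal orbits. If $x_i$ is strongly non-degenerate, then $r=n$.
\end{lem}

\begin{proof}
For $k\in K'\N$, formulas \eqref{iter} and \eqref{deg} give $\bar d(kT_i)=k\hat\mu(x_i)+\sum_sB(k\theta_s)+\mathrm{const}$. The constant is $0$ if $x_i$ is strongly non-degenerate. Compare this with \eqref{stair}. The linear terms agree, and the terms with rational frequency vanish. Now apply Lemma \ref{fourier}, noting that for fixed $j$ the numbers $K'T_i/(eT_j)$ are positive rational multiples of $T_i/T_j$.
\end{proof}

\begin{lem}\label{nondeg}
Let $\Sigma$ be non-degenerate. Then it is dynamically convex, the periods $T_i$ are pairwise incommensurable, and the principal orbits are the non-alternating ones. Let $\omega_j$ be their inverse periods, and let $\mathcal B=\{1/(2T_l)\mid x_l\text{ is alternating}\}$. Then for every $i$
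\begin{equation}\label{match}
\sum_s[\theta_s(x_i)]=\sum_j[T_i\omega_j]+\sum_{\beta\in\mathcal B}\big([2T_i\beta]-[T_i\beta]\big)\qquad\text{in }\cG.
\end{equation}
\end{lem}

\begin{proof}
All closed characteristics are visible, so the periods are incommensurable. By Lemma \ref{lift}, every odd iterate $y$ has $\partial\hat y=0$ and is therefore rising. Hence $\mu(x_i^k)=\bar d(kT_i)\ge\bar d(T_i)\ge n+1$. By parity, the even iterates of $x_i$ are rising exactly when $x_i$ is not alternating. So
$$\bar d(t)=\rho t+n-r+\sum_jB(t\omega_j)+\sum_{\beta\in\mathcal B}\big(B(2t\beta)-B(t\beta)\big).$$
At $t=kT_i$ the terms coming from $x_i$ vanish. Compare with \eqref{iter} and apply Lemma \ref{fourier}.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
We may assume (F). Then $D=1$ by Theorem \ref{key}. The definite orbit $x$ is strongly non-degenerate and $\mu(x^K)\equiv n-1\pmod 2$, so it is principal. By Lemma \ref{count} there are exactly $n$ principal orbits. \qed

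\subsection{Proof of Theorem \ref{B}}
Assume (F). As above, $D=1$ and there are $n$ principal orbits $x_1,\dots,x_n$, where $x_1$ is the given non-resonant one. Put $\omega_j=1/T_j$ for $j\le n$.

The rotation numbers of $x_1$ lie on $n-1$ independent lines of $\R/\Q$. By Lemma \ref{count}, each of these lines contains one of the numbers $\omega_j/\omega_1$, $2\le j\le n$. So $\omega_1,\dots,\omega_n$ are independent over $\Q$. For every $i\le n$, the numbers $\omega_j/\omega_i$ with $j\ne i$ then lie on $n-1$ independent lines. By Lemma \ref{count}, each of these lines contains a rotation number of $x_i$, and hence exactly one. Thus $x_i$ is irrationally elliptic and non-resonant.

Now let $\Sigma$ be non-degenerate, and suppose that there is an alternating orbit $y$, of period $1/(2\beta)$. It has at most $n-2$ rotation numbers. The $n$ numbers $\omega_j/(2\beta)$ are non-zero in $\R/\Q$ and span a space of dimension at least $n-1$ there. By \eqref{match}, a line containing exactly one of them contains a rotation number of $y$. Therefore exactly two of them, with indices $a$ and $b$, lie on a common line, and this line contains no rotation number of $y$. In particular $\beta$ lies in the plane $\Pi=\Q\omega_a+\Q\omega_b$. The part of \eqref{match} on that line reads
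$$0=\Big[\frac{\omega_a}{2\beta}\Big]+\Big[\frac{\omega_b}{2\beta}\Big]+\sum_{\beta'\in\mathcal B\cap\Pi,\ \beta'\ne\beta}\Big(\Big[\frac{\beta'}{\beta}\Big]-\Big[\frac{\beta'}{2\beta}\Big]\Big).$$

Apply the homomorphism $\cG\to\R/\Z$ sending $[\alpha]$ to $\alpha$ for irrational $\alpha$. It shows that the positive number $\omega_a+\omega_b+\sum_{\beta'\in\mathcal B\cap\Pi}\beta'$ is an odd multiple of $\beta$. The same argument applies to every element of $\mathcal B\cap\Pi$, with the same $a$ and $b$. These elements are pairwise incommensurable. So $\mathcal B\cap\Pi=\{\beta\}$, and $\omega_a+\omega_b=2l\beta$ for some $l\in\N$.

Put $\alpha=\beta/\omega_a$, and consider \eqref{match} for $x_a$ on the line through $\omega_b/\omega_a$. It says that $[\theta]=[2l\alpha]+[2\alpha]-[\alpha]$ for a single rotation number $\theta$. Since $\alpha$ is irrational, no two terms on the right cancel. This is a contradiction.

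Hence $\mathcal B=\emptyset$ and there are exactly $n$ simple closed characteristics. By \eqref{match}, the rotation numbers of $x_i$ are the $T_i/T_j$ modulo $\Z$. All iterates are rising, so \eqref{deg} gives the index formula. \qed

\subsection{Proof of Theorem \ref{C}}
First let $\Sigma$ be a dynamically convex pseudo-rotation. Then all mean indices are positive. The next two claims transpose arguments of \cite{CGG24} to our setting.

\medskip
{\bf Claim 1.} {\it $D=1$.}
\medskip

Apply Lemma \ref{jump} with $L=c+T_*$ and small $\epsilon$, and put $t=T+T_*/2\in\cM$. Suppose $V_j(t)\ne0$. By \eqref{bound}, there are orbits $x_i^{m_i+k}$ and $x_l^{m_l+k'}$ with $k\le0<k'$ and with action within $c$ of $t$, such that $C_j\ne0$ for the first and $C_{j+1}\ne0$ for the second. By Remark \ref{slope}, $N_i=N_l$. The first orbit gives $j\le2N_i+\epsilon+n$. The second gives $j+1\ge2N_i+\mu_-(x_l^{k'})\ge2N_i+n+1$. So all degrees of $V(t)$ have the parity of $n$, and the Euler characteristic gives $D=1$.

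\medskip
{\bf Claim 2.} {\it $r\ge n$.}
\medskip

Visible orbits exist by Lemma \ref{unit}(ii). The one of least positive action, $y=x_i^l$, satisfies $\deg y\le n+1\le\mu_-(y)\le\deg y$. Hence $\mu_-(x_i^k)=\bar d(kT_i)$ for all positive $k\equiv\pm l\pmod{K'}$. Insert \eqref{iter} and \eqref{stair}, cancel the linear terms, and average over these $k$. Each term $B(k\alpha)$ has mean zero: by equidistribution if $\alpha$ is irrational, and because $B$ is odd if $K'\alpha\in\Z$. So $n-r=-\gamma(l)\le0$.

\medskip
Let $\omega_j$ be the inverse periods of the principal orbits. They are pairwise incommensurable, so there is a $\Q$-linear map $\ell\colon\R\to\R$ for which the numbers $\ell(\omega_j)/\omega_j$ are distinct. Subtracting a real multiple of the identity, we may assume that $\ell(\omega_1)=0$ and $\ell(\omega_j)>0$ for $j\ne1$, after relabelling. The functional $\alpha\mapsto\ell(\alpha\omega_1)$ on $\R/\Q$ is positive on the $r-1\ge n-1$ numbers $T_1/T_j$. By Lemma \ref{count}, $x_1$ has $n-1$ rotation numbers and the functional is positive on all of them. Hence $x_1$ is definite. This proves the first statement.

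Now let $\Sigma$ be a non-degenerate pseudo-rotation. Clearly (a) implies (b), and (c) implies (a) by Theorem \ref{key} and Lemma \ref{nondeg}.

Assume (b). The positive $S^1$-equivariant symplectic homology of a star-shaped domain over $\Q$ is non-zero in degree $n+1$. So there is a good closed characteristic of index $n+1$, see \cite{GG20}. Call it $x_1^l$; here good means that $l$ is odd or $x_1$ is not alternating. Note that $\hat\mu(x_1)>0$. Apply Lemma \ref{jump} with $L=lT_1+1$ and small $\epsilon$, and put $j=2N_1+n$.

We have $V_j(T-L)=0$. Otherwise \eqref{bound} gives an orbit with action in $(T-L-c,T-L]$ and mean index in $[2N_1,2N_1+2n]$. By Remark \ref{slope} its mean index is at most $(T-L)\hat\mu(x_1)/T_1<2N_1$, which is absurd.

Let $a\in\cS\cap[T-L,T+L]$, and use a word of the form $\wrr^{2^v}$ in \eqref{les}. By Lemmas \ref{jump}(iii) and \ref{lift}, $\ker\partial$ contains $\hat y$ or $\check y$ for every $y$ of action $a$. Since $\dim V$ does not change at $a$, the kernel has half the dimension of $\bigoplus C(y)$. So these classes span it. Thus at $a$ the Poincar\'e polynomial of $V$ changes by the sum of $\zeta^{\mu(y)+1}-\zeta^{\mu(y)-1}$ over those $y$ with $\partial\hat y=0$.

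The orbit $y=x_1^{m_1+l}$ has index $j+1$. By Lemma \ref{lift}, $\partial\hat y=0$, and so $\partial\check y\ne0$. Hence $V_j\ne0$ just below its action. It follows that some orbit $x_i^{m_i+k}$ with action in $(T-L,T+L)$ has index $j-1=2N_1+n-1$. By Remark \ref{slope}, $N_i=N_1$ and $\hat\mu(x_i)>0$.

If $k>0$, then $\mu(x_i^k)=n-1$, contrary to (b). If $k<0$, the mean index is less than $2N_1$, contrary to $\mu-\hat\mu\le n-1$. So $k=0$, and \eqref{iter} gives $\sum_sB(m_i\theta_s(x_i))>n-1-\epsilon$. As $\epsilon\to0$, one value of $i$ occurs infinitely often. This $x_i$ has $n-1$ rotation numbers, and it is definite by Lemma \ref{cone}. \qed

\subsection{Proof of Theorem \ref{D}}
Both parts rest on the following consequence of Theorem \ref{key}. It plays the role that the smallness of the spectral norm plays in \cite{CS24,GG18}.

\begin{lem}\label{test}
Let $T$ and $\delta<\tau/6$ be as in Theorem \ref{key}, let $T'\in[T,T+\delta]$ and $b\in[0,\tau/2]$, and let $g\le f_b$ be the generating function of a small map. Assume that $V(g,\wt)\to V(b,\wt)$ is surjective for every time word $(b,\wt)$ with non-negative entries and total time $T'$. Then $g\ge f_{b-3\delta}$.
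\end{lem}

\begin{proof}
Take $\sigma$ and $\sigma'$ from Theorem \ref{key}, with $\ws$ beginning with $b$. Raise the second entry of $\ws$ by $T'-T$. By assumption, the image of $\sigma$ comes from a class $\tilde\sigma$ of the word in which $b$ is replaced by $g$. The product $\sigma'\tilde\sigma$ lies in a group $V(g,\wu)$ with $0<b+|\wu|\le2\delta$, and it is mapped to the generator of $V(b,\wu)$.

Raise $\wu$ slightly, so that $b+|\wu|<3\delta$ and $g+f_{|\wu|}$ has no non-zero critical point. This is possible by Sard's theorem, applied to the function $t(u)$ defined by $g(u)+f_t(u)=0$. We still have $V_n(g,\wu)\ne0$. The words $(g,\wu)$ and $(g,|\wu|)$ describe the same map, which has no non-zero fixed point. So a zigzag and Lemma \ref{basic}(i), (ii) give
$$0\ne V_n(g,|\wu|)=H^0(\R^{2n},\{g+f_{|\wu|}<0\}).$$
Hence $g\ge-f_{|\wu|}=f_{-|\wu|}\ge f_{b-3\delta}$.
\end{proof}

{\it Proof of} (i). Extend $G$ to be $0$-homogeneous. The Reeb flow of $(1+sG)\lambda$ is conjugate to the flow $\phi_s^t$ of $H_s=H/(1+sG)$ on $\{H_s=1\}$. Take $\tau$ small enough for all these flows, and let $f^s_t$ be their generating functions. The Hamilton--Jacobi equation in the parameter $s$ reads
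$$\partial_sf^s_t(u)=\int_0^t(\partial_sH_s)(\phi_s^{t'}z)\,dt',\qquad u=\tfrac12(z+\phi_s^tz).$$
So for $t\ge0$ the function $f^s_t$ is non-increasing in $s$, and $f^1_b\ne f_b$ for $b=\tau/2$.

Suppose that no closed orbit meets $\operatorname{supp}G$, for any $s\in[0,1]$. Then all periods of the flows $\phi_s$ lie in $\cS$. Take $T'\in[T,T+\delta]\setminus\cS$. For $(b,\wt)$ as in Lemma \ref{test}, the continuation map from the corresponding word of $H_1$ to $V(b,\wt)$ is an isomorphism by Lemma \ref{basic}(i). It factors through $V(f_b^1,\wt)$. So $f^1_b\ge f_{b-3\delta}$. By Lemma \ref{cone}, $\delta$ can be arbitrarily small. Hence $f_b^1=f_b$, a contradiction.

\medskip
{\it Proof of} (ii). We use the displacement argument of \cite{JS24}. The letters $C_i$ denote positive constants independent of $m$. Put $T=mT_1$ and $\Lambda=\operatorname{Lip}(\phi^T|_\Sigma)\ge1$. We may assume that $\eta_m$ is small. Let $Q$ be the largest power of $2$ below $\kappa/\eta_m$, so that $\delta\le2T_1\eta_m/\kappa$. Fix $T'\in[T,T+\delta]\setminus\cS$.

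Let $z\in\Sigma$ and $\Delta=|\phi^Tz-z|$. If $\Delta\le4\delta\max_\Sigma|\nabla H|$, the required estimate holds at $z$. Otherwise $\phi^{T'}$ displaces the ball $U\subset\Sigma$ with center $z$ and radius $\varrho=\Delta/(4\Lambda)$. Choose a $2$-homogeneous $g\le0$ supported in the cone over $U$, with Hessian bounded by a small fixed constant and with $g(z)\le-\varrho^2/C_1$.

The functions $sg$, $0\le s\le1$, generate small maps that preserve this cone and are the identity outside it. Their compositions with $\phi^{T'}$ have no non-zero fixed point. By Lemma \ref{basic}(i), Lemma \ref{test} applies with $b=0$. It gives $\varrho^2/C_1\le f_{3\delta}(z)\le C_2\delta$, that is, $\Delta\le C_3\Lambda\sqrt{\eta_m}$.

Every $C^l$ norm of $\phi^t|_\Sigma$ grows at most exponentially in $t$. So the last statement follows from this estimate and the interpolation inequalities. \qed

\end{document}
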